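# Optimal rates of collapse of K3 surfaces along the Satake compactification

Claude

*Autonomous unpublished manuscript*

**Abstract.** Odaka and Oshima attached a compact metric space to every point of the adjoint Satake compactification of the moduli space of Ricci-flat K3 surfaces. They conjectured that this assignment is Gromov–Hausdorff continuous and proved part of the conjecture, which Ouyang and Tian completed. We determine the optimal rate of this continuity. At every point, a displacement $\delta$ of the periods in Satake's embedding changes the metric space by $O(\sqrt{\delta\log(1/\delta)})$. Neither the exponent nor the logarithm can be improved, even for polarized K3 surfaces. We also prove a Hölder estimate that is uniform on the whole compactification.

## 1. Introduction

### 1.1 Background

Let $\Lambda$ be the K3 lattice and $\mathcal D$ the space of positive definite $3$-planes in $\Lambda_{\mathbb R}$. The quotient $\mathcal M=O(\Lambda)\backslash\mathcal D$ parametrizes hyperkähler K3 surfaces, with ADE singularities allowed. Its Satake compactification $\overline{\mathcal M}$ for the adjoint representation has six boundary strata. Odaka and Oshima [OO, §6.2] defined the *geometric realization map* $\Phi$ from $\overline{\mathcal M}$ to compact metric spaces of diameter one. Its boundary values are:

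- on $\mathcal M(a)$, the bases of elliptic K3 surfaces with their McLean metrics (tropical K3 surfaces);
- on $\mathcal M(b_1)$ and $\mathcal M(c_1)$, the flat orbifolds $T^3/\pm1$ and $T^2/\pm1$;
- on $\mathcal M(b_2)$, $\mathcal M(c_2)$ and $\mathcal M(d)$, the segment $[0,1]$.

Building on [GW, GTZ], they proved that $\Phi$ is continuous on $\mathcal M\cup\mathcal M(a)$ and on the closure of $\mathcal M(a)$ [OO, Theorems 6.8, 6.9]. Sun and Zhang [SZ] then classified the collapsed limits, and Ouyang and Tian [OT] proved continuity everywhere.

These theorems are qualitative. Error estimates are available for the families obtained by gluing [GW, CVZ, Fos, HSVZ], whose periods approach the boundary in a prescribed way. Here we treat arbitrary periods.

### 1.2 Outline of this paper

Satake [Sat] embeds $\mathcal D$ into a space of symmetric matrices of trace one. The closures of two sufficiently large Siegel sets then cover $\overline{\mathcal M}$. Let $\overline{\mathfrak S}$ be either closure and let $\delta$ be the Euclidean distance on it (see §2). Put
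$$\varpi(s)=\sqrt{s\log(2+1/s)} .$$

**Theorem I** (proved in §7).

1. *There is $C$ such that $d_{GH}(\Phi(x),\Phi(y))\le C\,\delta(x,y)^{1/8}$ for all $x,y\in\overline{\mathfrak S}$.*
2. *For every $y\in\overline{\mathfrak S}$ there is $C_y$ such that*
$$d_{GH}(\Phi(x),\Phi(y))\le C_y\,\varpi(\delta(x,y))\qquad\text{for all }x\in\overline{\mathfrak S}.$$
3. *The rate in (2) is optimal. A very general point of $\mathcal M(a)$ has a representative $y$ and a sequence $x_k\to y$ in $\mathcal D$ with $d_{GH}(\Phi(x_k),\Phi(y))\ge c\,\varpi(\delta(x_k,y))$ for some $c>0$. For every $d$, there are such sequences of polarized K3 surfaces of degree $2d$.*

The realization map of the polarized moduli space factors through $\Phi$ [OO, Remark 6.6], so the theorem covers that case too. We do not prove that $C_y$ can be taken independent of $y$, and we do not claim that $1/8$ is the best uniform exponent.

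The main analytic input has an absolute constant and no hypothesis on the singular fibers.

**Theorem II** (= Theorem 5.2). *Let $X\to S$ be an elliptic K3 surface with a Ricci-flat Kähler metric of volume $1$, diameter $D$ and fiber area $\epsilon$. Give $S$ the McLean metric of area $1/\epsilon$, and let $T$ be a median of $\operatorname{Im}\tau$, where $\tau$ is the reduced modulus of the fibers. Then*
$$d_{GH}(X,S)\le C\big(\sqrt{\epsilon T}+D\,\varpi(\epsilon^2)\big).$$

In §3 we convert integral estimates into estimates of distances. In §4 we compare every K3 metric with a flat Kummer orbifold. This gives the diameter in terms of the periods, up to a bounded factor; for polarized one-parameter degenerations, sharp diameter bounds are due to Li and Tosatti [LT]. In §5 we prove Theorem II. These sections suffice for Theorem I(1), and so give a proof of the Odaka–Oshima conjecture that does not use [SZ, OT]. In §6 we treat the flat strata, where we use the structure of three-dimensional limits from [SZ].

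Comparison with a metric that is flat on the fibers goes back to [GW, GTZ], and the scale $\sqrt{\epsilon\log(1/\epsilon)}$ appears in the analysis of the Ooguri–Vafa metric in [GW]. Joining periods by successive hyperkähler rotations is familiar from the theory of the period map. The harmonic coordinates in §6 follow the method of Cheeger and Colding [CC].

We write $A\asymp B$ if $cB\le A\le CB$. Constants depend only on the Siegel sets unless stated otherwise. In §3, §5.1 and §5.2 they are absolute.

## 2. Satake compactification and the Kummer locus

### 2.1 Setting

For $P\in\mathcal D$, let $X_P$ be the corresponding hyperkähler K3 surface of volume one and $D(P)$ its diameter. Its Kähler classes have square $2$. The space $X_P$ depends continuously on $P$ [OO, Proposition 6.7 and its proof], so it suffices to prove estimates for very general $P$. We write $\operatorname{dist}$ for an invariant Riemannian distance on $\mathcal D$.

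The orthogonal complement of the Kummer lattice has a basis $e_{ab}$ corresponding to the forms $dx_a\wedge dx_b$ on $T^4$. Let $W$ be the real span of the Kummer lattice. Put
$$e_1=e_{12},\qquad e_2=e_{13},\qquad e_3=e_{23}\ \text{(type 1)}\quad\text{or}\quad e_3=e_{14}\ \text{(type 2)}.$$
These give the two $O(\Lambda)$-classes of complete rational isotropic flags [OO, §§6.1, 6.3.3]. Let $e_i^*$ be the multiple of the complementary $e_{cd}$ with $(e_i,e_i^*)=1$. Let $N$ be the unipotent radical of the stabilizer of the flag.

For $a=(a_1,a_2,a_3)\in\mathbb R_{>0}^3$ set
$$\epsilon_1=a_1a_2a_3,\qquad\epsilon_2=a_2a_3,\qquad\epsilon_3=a_3 .$$
Let $t_a$ multiply $e_i$ by $\epsilon_i^{-1}$ and $e_i^*$ by $\epsilon_i$, and fix $W$. With $P_o=\langle e_i+e_i^*\rangle_{i}$, put $P(n,a)=nt_aP_o$. The Siegel set $\mathfrak S$ consists of the $P(n,a)$ with $n$ in a large closed ball of $N$ and all $a_i$ at most a large constant.

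Give $\Lambda_{\mathbb R}$ the Euclidean product associated with $P_o$, and write $\hat g=\bigwedge^2g$. Satake's embedding sends $gP_o$ to $\hat g\,{}^t\hat g$ divided by its trace. Thus $P(n,a)$ goes to the normalization of
$$\hat n\,A(a)\,{}^t\hat n,\qquad A(a)=(\epsilon_1\epsilon_2)^2\,\hat t_a^{\,2}.$$
The entries of the diagonal matrix $A(a)$ are monomials in the $a_i^2$. On $e_1\wedge e_2$, $e_1\wedge e_3$, $e_2\wedge e_3$ and $e_1\wedge W$ they are, respectively,
$$1,\qquad a_2^2,\qquad a_1^2a_2^2,\qquad a_2^2a_3^2 .$$
We obtain $\overline{\mathfrak S}$ by allowing $a_i=0$, and we write $\Phi(n,a)$ for the values of $\Phi$ on it. Satake's map is a smooth embedding on $\mathcal D$ and on each boundary component [Sat, BJ].

### 2.2 The boundary values

Let $\bar n\in N$ act as $n$ on $\langle e_i\rangle_i$, preserve $\langle e_i^*\rangle_i$, and fix $W$. Then $X_{P(\bar n,a)}$ is the flat orbifold $T^4/\pm1$ with metric $\sum l_k^2\theta_k^2$, where $\theta_k-dx_k$ is a bounded combination of $dx_1,\dots,dx_{k-1}$. Reading off the periods gives, up to constant factors,
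$$l_1^2=\frac{\epsilon_3^{\pm1}}{\epsilon_1\epsilon_2},\qquad l_2^2=\frac{\epsilon_2\epsilon_3^{\mp1}}{\epsilon_1},\qquad l_3^2=\frac{\epsilon_1\epsilon_3^{\mp1}}{\epsilon_2},\qquad l_4^2=\epsilon_1\epsilon_2\epsilon_3^{\pm1}.\tag{2.1}$$
Upper signs always refer to type 1. In type 1 we have $(l_2,l_3,l_4)/l_1\asymp(a_2,\,a_1a_2,\,a_1a_2^2a_3^2)$. In type 2 all three ratios are $O(a_2a_3^2)$.

By [OO, §6.2 and Theorem 6.10], the boundary values of $\Phi$ are the following.

- If $a_2=0$, the point lies over $\mathcal M(d)$ and $\Phi=[0,1]$.
- If $a_1=0$ and $a_2a_3>0$, it lies over $\mathcal M(a)$. Then $\Phi$ is the base of an elliptic K3 surface with fiber class $e_1$ and period plane $V=nt_a\langle e_2+e_2^*,e_3+e_3^*\rangle$ modulo $e_1$.
- If $a_3=0<a_2$, then $\Phi$ is the limit of the flat orbifolds above. In type $k$ the point lies over $\mathcal M(b_k)$ if $a_1>0$, and over $\mathcal M(c_k)$ if $a_1=0$.

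**Lemma 2.1.** *Let $\delta$ be the distance between $(n,a)$ and $(n',a')$. Then*
$$|a_2^2-a_2'^2|+a_2^2|a_1^2-a_1'^2|+a_2^2|a_3^2-a_3'^2|\le C\delta .$$
*If all $a_i>0$, then $\operatorname{dist}(P(n,a),P(n',a))\le C\sqrt\delta/a_2$.*

*Proof.* Put $m=n'^{-1}n$, and let $z,z'\asymp1$ be the factors normalizing the traces. Then
$$z\,\hat mA(a)-z'A(a')\,{}^t\hat m^{-1}=O(\delta).$$
In a suitably ordered weight basis, $\hat m$ is unipotent and upper triangular. The diagonal entries give $z-z'=O(\delta)$ and $A(a)-A(a')=O(\delta)$, which proves the first claim.

The strictly upper triangular entries give $(\hat m-1)A(a)=O(\delta)$. Since $m$ is bounded, $(\hat m-1)A(a)^{1/2}=O(\sqrt\delta)$. For $k=t_a^{-1}mt_a$ this reads $({}^t\hat k-1)A(a)^{1/2}=O(\sqrt\delta)$. So ${}^tk$ moves the pair $(e_1\wedge e_2,e_1\wedge e_3)$ by $O(\sqrt\delta/a_2)$.

This pair determines the flag, so its orbit map on ${}^tN$ is an injective immersion. As $k$ is bounded, $k-1=O(\sqrt\delta/a_2)$. ∎

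## 3. Preparing estimates of distances

Let $M$ be a closed manifold of dimension at most $4$ with $\operatorname{Ric}\ge0$, or a closed Alexandrov surface of nonnegative curvature. Let $\mu$ be its volume measure, normalized to mass one. Both are $\mathrm{RCD}(0,4)$ spaces (see [Pet] for surfaces).

We use the Bishop–Gromov inequality, the Poincaré inequality with constant $C\operatorname{diam}(M)^2$, and the weak $(1,1)$ inequality for the Hardy–Littlewood maximal operator $\mathsf M$. Let $H_t$ be the heat semigroup and $p_t$ its kernel. By the Gaussian estimates [JLZ],
$$p_{\rho^2}(x,z)+\rho|\nabla_zp_{\rho^2}(x,z)|\le CQ_\rho(x,z),\qquad Q_\rho(x,z):=\frac{e^{-d(x,z)/\rho}}{\mu(B(x,\rho))}.\tag{3.1}$$
We also write $Q_\rho$ for the integral operator. It satisfies $Q_\rho1\le C$.

Let $f\in W^{1,2}$ be bounded with $|\nabla f|^2\le h$, and put $F(x,\rho)=H_{\rho^2}f(x)$. The Bakry–Ledoux inequality [BL, EKS] states that
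$$|\nabla_xF|^2+\tfrac18|\partial_\rho F|^2\le H_{\rho^2}h.\tag{3.2}$$
Call $x$ *good* if $f$ is continuous at $x$ and $\mathsf Mh(x)\le4$.

**Lemma 3.1.** *If $x,x'$ are good, then $|f(x)-f(x')|\le Cd(x,x')$ and $|f(x)-\int f\,d\mu|\le C\operatorname{diam}M$.*

*Proof.* By (3.1), $H_{\rho^2}h\le C$ on $B(x,\rho)$ for every $\rho$. Integrating (3.2) gives
$$|f(x)-F(z,\rho)|\le C\rho\qquad\text{if }d(x,z)\le\rho.\tag{3.3}$$
Take $\rho=d(x,x')$ or $\rho=\operatorname{diam}M$. ∎

To make the Lipschitz constant one, we let the smoothing scale vary along a geodesic. Let $\gamma:[0,d]\to M$ be a minimizing geodesic from $x$ to $x'$. For $r>0$ put
$$\rho(s)=r\Big(1+\frac{\min(s,d-s)}r\Big)^{2/5},\qquad b(s)=\mu\big(B(\gamma(s),\rho(s))\big).$$
In integrals over $s$, all quantities are evaluated at $\gamma(s)$ and $\rho(s)$.

**Lemma 3.2.** *For every $k\ge0$,*
$$\int\rho^{-3}ds\le Cr^{-2},\qquad\int\frac b\rho\,Q_\rho k\,ds\le C\|k\|_{L^1}.\tag{3.4}$$
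*If $x,x'$ are good, then*
$$|f(x)-f(x')|\le d+Cr+C\int\Big(\sqrt{H_{\rho^2}h}-1\Big)_+ds.\tag{3.5}$$

*Proof.* Since $(1+s)^{-6/5}$ is integrable on $[0,\infty)$, we have $\int\rho^{-3}\le Cr^{-2}$ and $\int\rho'^2\le Cr$.

For the second inequality it suffices to bound $\int\rho^{-1}e^{-d(\gamma(s),z)/\rho}ds$ uniformly in $z$. Let $\gamma(s_0)$ be nearest to $z$, so that $d(\gamma(s),z)\ge|s-s_0|/2$. Put $\rho_0=\rho(s_0)$ and $v=|s-s_0|/\rho_0$. For $v\le1$ we have $\rho\ge\frac35\rho_0$, because $|\rho'|\le\frac25$. For $v\ge1$ we have $\rho\le\rho_0(1+v)^{2/5}$, so the integrand is at most $C\rho/|s-s_0|^2\le C\rho_0^{-1}v^{-8/5}$. Both ranges contribute $O(1)$.

Finally, (3.2) gives $|\frac d{ds}F(\gamma(s),\rho(s))|\le\sqrt{1+8\rho'^2}\,\sqrt{H_{\rho^2}h}$. Integrate this, and use (3.3) at both ends. ∎

## 4. Comparison with flat Kummer orbifolds

**Proposition 4.1.** *Let $\sigma=\operatorname{dist}(P,P')\le1$ and $D=D(P)$.*

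1. *$D(P')\asymp D$.*
2. *$d_{GH}(X_P,X_{P'})\le CD\sqrt\sigma$. Hence $d_{GH}(\Phi(P),\Phi(P'))\le C\sqrt\sigma$.*
3. *For every $\eta>0$ there are $\eta D$-dense finite families $p_k\in X_P$ and $p_k'\in X_{P'}$ with $|d(p_k,p_l)-d'(p'_k,p'_l)|\le C_\eta D\sigma$.*

*Proof.* By the singular value decomposition,
$$P=\langle x_1,x_2,x_3\rangle,\qquad P'=\langle x_i\cosh t_i+y_i\sinh t_i\rangle_{i},$$
where the $x_i,y_i$ are mutually orthogonal, $x_i^2=-y_i^2=2$, and $0\le t_i\le C\sigma$. Change one vector at a time. At each step the other two vectors define a complex structure. For very general $P,P'$ its Picard group is trivial, so its Kähler cone is the positive cone.

By Yau's theorem, each step therefore compares two Ricci-flat Kähler forms $\omega,\omega'$ on one complex surface, with the same volume form $\mu$. The measure $\mu$ is the same in all three steps. The relative eigenvalues are $\lambda\ge1$ and $\lambda^{-1}$, and
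$$\int(\lambda+\lambda^{-1})\,d\mu=\int\omega\wedge\omega'=2\cosh t_i .$$
So $\psi=\lambda^{1/2}-1$ satisfies $\|\psi\|_{L^2}\le C\sigma$. The two lengths of a tangent vector differ by a factor of at most $1+\psi$.

The segment inequality [CC, Theorem 2.11] gives $\iint(d'-d)_+\le CD\sigma$, and likewise with the metrics exchanged. By Bishop–Gromov, $\iint d\asymp D$. This proves (1). Summing over the three steps gives $\iint|d-d'|\le CD\sigma$.

A number of independent $\mu$-random points depending only on $\eta$ is $\eta D$-dense for both metrics with probability at least $1/2$. Markov's inequality now gives (3).

For (2), consider one step and rescale so that $D=1$. Let $G$ be the set where $\mathsf M(\psi^2)\le1$ for both metrics. Its complement has measure at most $C\sigma^2$, so $G$ is $C\sqrt\sigma$-dense for both metrics. For $x,x'\in G$, apply (3.5) with $f=d'(x,\cdot)$, $h=(1+\psi)^2$ and $r=\sqrt\sigma$. Since $b\ge c\rho^4$, the integral there is at most
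$$C\int\sqrt{Q_\rho\psi^2}\,ds\le C\Big(\int\frac b\rho Q_\rho\psi^2\Big)^{1/2}\Big(\int\rho^{-3}\Big)^{1/2}\le\frac{C\sigma}r .$$
Thus $d'\le d+C\sqrt\sigma$ on $G$. The reverse inequality follows by symmetry. ∎

**Corollary 4.2.** *On $\mathfrak S$ we have*
$$D(P(n,a))^2\asymp\frac{\epsilon_3^{\pm1}}{\epsilon_1\epsilon_2},\tag{4.1}$$
$$d_{GH}\big(\Phi(n,a),\Phi(n,a_1,a_2,0)\big)\le C\sqrt{a_3}.\tag{4.2}$$

*Proof.* The element $\bar n^{-1}n$ is bounded and acts trivially on $\langle e_1,e_2,e_3\rangle$. Conjugation by $t_a^{-1}$ multiplies each of its root coordinates by a monomial divisible by $a_3$. Hence
$$\operatorname{dist}\big(P(n,a),P(\bar n,a)\big)\le Ca_3.\tag{4.3}$$
Apply Proposition 4.1 a bounded number of times and use §2.2. ∎

## 5. Collapsing to tropical K3 surfaces

### 5.1 An a priori estimate

Let $\pi:X\to S=\mathbb P^1$ be a smooth elliptic K3 surface, not necessarily algebraic. Let $g$ be a Ricci-flat Kähler metric with Kähler form $\omega$, fiber area $\epsilon$, and volume form $\mu=\omega^2/2$ of mass one. Put $\mu_S=\pi_*\mu$. The McLean metric is $\omega_S=\epsilon^{-1}\mu_S$.

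Locally on the regular part, the fibers are $\mathbb C/(\mathbb Z+\tau(y)\mathbb Z)$ and the McLean metric is $\operatorname{Im}\tau\,|q(y)\,dy|^2$, with $q$ holomorphic and nonzero. There are at most $24$ singular values. By Kodaira's classification, near each of them the conformal factor is comparable to $|y|^{-2k}$ or to $|y|^{-2k}\log(1/|y|)$, with $0\le k\le5/6$. Its logarithm is therefore superharmonic everywhere, and $S$ is an Alexandrov surface of nonnegative curvature. When $\operatorname{Im}\tau$ is regarded as a function on $S$, we take $\tau$ in the standard fundamental domain.

The local translations $z\mapsto z+\alpha+\beta\tau(y)$, for $(\alpha,\beta)\in\mathbb R^2/\mathbb Z^2$, are holomorphic and preserve $\mu$. Averaging over them is well defined on the union $X^\circ$ of the smooth fibers. We denote the average by a tilde. So $\tilde\omega$ is a Kähler form on $X^\circ$ that is flat on the fibers.

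Define $\vartheta$, $\kappa$ and $u$ by
$$\operatorname{tr}_\omega\tilde\omega=2+\vartheta,\qquad\tilde\omega^2/2=\kappa\mu,\qquad\omega|_{\rm fiber}=u\,\tilde\omega|_{\rm fiber}.$$
Every translate of $\omega$ has volume form $\mu$, so $\vartheta\ge0$. Averaging $\omega\wedge\tilde\omega$ gives $\kappa=1+\tilde\vartheta/2\ge1$. Also $\tilde u=1$.

Since $\mu=\pi^*\omega_S\wedge\tilde\omega$, we have $\operatorname{tr}_\omega\pi^*\omega_S=u$. In an $\omega$-unitary frame with vertical first vector, the first diagonal entry of $\tilde\omega$ is $1/u$ and the second is at least $\kappa u$. Thus
$$|d\pi|^2\le u,\qquad u+u^{-1}\le2+\vartheta.\tag{5.1}$$

**Lemma 5.1.** $\displaystyle\int_X\vartheta\,d\mu\le C\epsilon^2$.

*Proof.* Define $\psi$ on $X^\circ$ by $\tilde\psi=0$ and $dd^c\psi=\tilde\omega-\omega$ on each fiber. We claim that this equation holds on the total space $X^\circ$.

The closed form $\xi=\omega+dd^c\psi-\tilde\omega$ has average zero and vanishes on the fibers. Write
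$$\xi=\sqrt{-1}\,(\xi_0\,dy\wedge d\bar y+\xi_1\,dy\wedge d\bar z+\bar\xi_1\,dz\wedge d\bar y).$$
Closedness gives $\partial_z\xi_1=0$ and $\partial_z\xi_0=\partial_y\bar\xi_1$. As $\xi_1$ is periodic in $z$, it is independent of $z$, and $\xi_0$ is real affine in $z$. The translate of $\xi$ therefore depends affinely on $(\alpha,\beta)$. It is also periodic in $(\alpha,\beta)$, hence constant. So $\xi=\tilde\xi=0$.

It follows that $E=\pi_*(\psi\omega)$ satisfies $dd^cE=\pi_*(\vartheta\mu)\ge0$. Let $\mathcal G_\tau$ be the Green function of the flat fiber. With integrals taken for the Haar probability measure,
$$E=\epsilon^2\iint\mathcal G_\tau(z-z')\,u(z)u(z').$$
The theta function formula gives $\mathcal G_\tau(z)\le C(\operatorname{Im}\tau+\log^+(1/|z|))$, where $|z|$ is the distance to the lattice. Since $\tilde u=1$, we obtain
$$E\le C\epsilon^2\Big(\operatorname{Im}\tau+\log\sup_{\rm fiber}u\Big).$$

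Let $y=0$ be a singular value. The $j$-function has degree at most $24$, so $\operatorname{Im}\tau\le C\log(1/|y|)+O(1)$. Also $u=\operatorname{tr}_\omega\pi^*\omega_S=O(|y|^{-2})$. Hence
$$E\le C\epsilon^2\log(1/|y|)+O(1),$$
where only the $O(1)$ depends on $X$.

So $E+C\epsilon^2\log|y|$ extends subharmonically across $0$. On $\mathbb P^1$, the current $dd^cE$ is then $\pi_*(\vartheta\mu)$ plus at most $24$ atoms, each of mass at least $-C\epsilon^2$. Its total mass is zero, which proves the lemma. ∎

### 5.2 Gromov–Hausdorff distance to the base

**Theorem 5.2.** *Let $D=\operatorname{diam}X$ and suppose that $\mu_S\{\operatorname{Im}\tau\le T\}\ge1/2$. Put $w=\sqrt{\epsilon T}+D\varpi(\epsilon^2)$. Then $d_{GH}(X,S)\le Cw$.*

*Proof.* The singular fibers and the singular values have zero capacity, so they can be ignored when checking that a bounded function is in $W^{1,2}$.

**Step 1. Most fibers are small.** Apply the Poincaré inequality on $X$ to $d_S(y,\pi(\cdot))$, where $y$ is an end of a diameter of $S$. Since $\int u\,d\mu=1$, we get $\operatorname{diam}S\le CD$. So we may assume that $w/D$, and hence $\epsilon$, is small. Moreover,
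$$\mu_S(B(y,r))\ge c(r/D)^2\qquad\text{for }r\le D.$$

By (3.1), the heat kernel of $S$ satisfies $\|p_t(y,\cdot)-1\|_{L^p}\le C(D^2/t)^{1-1/p}$ for $t\le D^2$. For larger $t$ this norm decays exponentially in $t/D^2$. So the Green function of $(S,\mu_S)$ has $L^p$ norm at most $CpD^2$.

For $\phi=\log(1+|j|^2)$, the measure $(\Delta\phi)\mu_S$ has total variation at most $C\epsilon$. Therefore
$$\Big\|\phi-\int\phi\,d\mu_S\Big\|_{L^p}\le CpD^2\epsilon .$$
We have $\operatorname{Im}\tau\asymp1+\phi$. Taking $p=1$ gives $\int\phi\,d\mu_S\le C(T+D^2\epsilon)$. Now take $p=2\log(1/\epsilon)$ and use Chebyshev's inequality. This gives $\epsilon\operatorname{Im}\tau\le Cw^2$ outside a set of measure $\epsilon^2$. Off that set, the fibers have $\tilde g$-diameter at most $C_0w$.

From now on divide all lengths by $D$. Then $\epsilon\le Cw$. Let $G$ be the set of $x\in X^\circ$ such that

- the fiber through $x$ has $\tilde g$-diameter at most $C_0w$;
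- $\mathsf M\vartheta(x)\le1$, both on $X$ and on the flat fiber through $x$;
- $\mathsf M\tilde\vartheta(\pi(x))\le1$ on $S$.

By Lemma 5.1, $\mu(X\setminus G)\le C\epsilon^2$.

**Step 2. Upper bound for distances.** Let $f$ be $1$-Lipschitz on $X$. On a flat fiber, $|\nabla f|^2\le u\le2+\vartheta$. Lemma 3.1 gives $|f(x)-\tilde f(\pi(x))|\le Cw$ for $x\in G$.

Let $Z$ be the $\tilde g$-horizontal lift of a unit vector on $S$. It is translation invariant, so the derivative of $\tilde f$ in that direction is the fiber average of $Zf$. The fiber average of $g(Z,Z)$ is $\tilde g(Z,Z)=\kappa$. Hence $|\nabla\tilde f|^2\le\kappa$.

Apply (3.5) on $S$ with $h=\kappa$ and $r=w$. Since $b\ge c\rho^2$, (3.4) bounds the integral there by $C\int Q_\rho\tilde\vartheta\,ds\le C\epsilon^2/w\le Cw$. Taking $f=d(x,\cdot)$, we obtain
$$d(x,x')\le d_S(\pi(x),\pi(x'))+Cw\qquad(x,x'\in G).\tag{5.2}$$

**Step 3. Density of $G$.** Let $x\in G$ and $C_1w\le r\le1$, with $C_1$ large. By (5.2),
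$$\mu(B(x,r))\ge\mu_S(B(\pi(x),r/2))-C\epsilon^2\ge cr^2 .$$
Suppose that $z$ is at distance $R\ge C_1w$ from $G$. Bishop–Gromov then gives $cR^2\le\mu(B(z,R))\le C\epsilon^2$. Thus $G$ is $Cw$-dense in $X$, and
$$\mu(B(z,r))\ge cr^2\qquad(z\in X,\ w\le r\le2).\tag{5.3}$$
The volume bound on $S$ shows that $\pi(G)$ is $Cw$-dense in $S$.

**Step 4. Lower bound for distances.** Here we use the cancellation $\tilde u=1$. Write $u-1=v_1+v_2$ as follows. On the part of a fiber lying in $G$, let $v_1$ be $u-1$ minus its mean over that part. Outside $G$, let $v_1=0$.

On $G$ we have $u\le3$, so $(u-1)^2\le3\vartheta$ by (5.1). Hence $\|v_1\|_{L^2}\le C\epsilon$. Since $\tilde u=1$,
$$\|v_2\|_{L^1}\le2\int_{X\setminus G}|u-1|\,d\mu\le C\epsilon^2 .$$
On each fiber, $v_1$ has mean zero, and by (5.2) it is supported in a set of diameter at most $Cw$. The gradient bound in (3.1) therefore gives
$$|H_{\rho^2}v_1|\le C\frac w\rho\,Q_\rho|v_1|\qquad(\rho\ge w).$$
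Take $r=w$ in Lemma 3.2. By (5.3) and Cauchy–Schwarz,
$$\int|H_{\rho^2}u-1|\,ds\le Cw\Big(\int\frac b\rho Q_\rho v_1^2\Big)^{1/2}\Big(\int\rho^{-3}\Big)^{1/2}+\frac{C\|v_2\|_{L^1}}w\le Cw .$$
Now apply (3.5) with $f=d_S(\pi(x),\pi(\cdot))$ and $h=u$. It gives $d_S(\pi(x),\pi(x'))\le d(x,x')+Cw$ on $G$. With Steps 2 and 3, this proves the theorem. ∎

### 5.3 Estimates in terms of periods

Let $P=P(n,a)$ be very general. Consider the complex structure on $X_P$ whose Kähler class is $nt_a(e_1+e_1^*)$. Its Picard group is $\mathbb Ze_1$. So it has an elliptic fibration with fiber class $e_1$ [OO, Fact 4.14] and fiber area $\epsilon_1$. The base, rescaled, is $\Phi(n,0,a_2,a_3)$.

To bound $T$ we use the Jacobian fibration. Choose an isotropic $e^\vee\in\Lambda$ orthogonal to $e_2,e_3$, with $(e^\vee,e_1)=1$. Lift the plane $V$ of §2.2 to $\langle e_1,e^\vee\rangle^\perp$. The K3 surface $J$ with this period is the Jacobian [OO, Fact 4.15]. It has the same base and the same $\tau$, and its Picard lattice is $\langle e_1,e^\vee\rangle$. For $0<\epsilon<1$ the class $\epsilon^{-1}e_1+\epsilon e^\vee$ is Kähler. Let $J_\epsilon$ denote $J$ with the Ricci-flat metric in this class.

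The involution $z\mapsto-z$ preserves the class, hence $\omega$ and $\tilde\omega$. So the zero section and all its translates are $\tilde g$-orthogonal to the fibers. Writing $z=\alpha+\beta\tau$, we get
$$|d\beta|^2_{\tilde g}=(\epsilon\operatorname{Im}\tau)^{-1}\qquad\text{on }J_\epsilon.\tag{5.4}$$
Where $\operatorname{Im}\tau>1$, the function $\cos2\pi\beta$ is well defined.

**Lemma 5.3.** *In Theorem 5.2, applied to $X_P$, one can take $T=C/(\epsilon_2\epsilon_3)$.*

*Proof.* The period of $J_\epsilon$ is obtained by applying $n_0n_1$ to the rectangular Kummer period with parameters $(\epsilon,\epsilon_2,\epsilon_3)$. Here $n_1$ fixes $e_1,e_1^*$ and acts as $n$ on $e_1^\perp/e_1$. The element $n_0=\exp(e_1\wedge v)$, with $v\in\langle e_2,e_3\rangle\oplus W$, is the transvection sending $e_1^*$ to $e^\vee$.

For $\epsilon=1/2$, conjugating $n_0n_1$ by the inverse of the corresponding diagonal element keeps it bounded. So Proposition 4.1(1) and (2.1) give $\operatorname{diam}(J_{1/2})^2\le C/(\epsilon_2\epsilon_3)$.

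Suppose that $T\ge4$ and $\mu_S\{\operatorname{Im}\tau\ge T\}\ge1/2$. Let $\chi$ be a fixed cutoff function of $\operatorname{Im}\tau/T$, equal to $0$ below $1/2$ and to $1$ above $1$. On $J_{1/2}$, the function $f=\chi\cos2\pi\beta$ has mean zero and $\int f^2d\mu\ge1/4$.

We have $\int|\nabla\chi|^2d\mu\le C/T$. This follows from $\tilde u=1$, the conformal invariance of the Dirichlet integral on $S$, and $\deg j\le24$. The form $d\beta\wedge d^c\beta$ is translation invariant, so we may replace $\omega$ by $\tilde\omega$ when integrating against it. By (5.4) and Lemma 5.1,
$$\int\chi^2|d\beta|_g^2\,d\mu=\int\chi^2|d\beta|^2_{\tilde g}\,\kappa\,d\mu\le C/T .$$
The Poincaré inequality gives $T\le C\operatorname{diam}(J_{1/2})^2$. ∎

**Corollary 5.4.** *On $\mathfrak S$ we have*
$$d_{GH}\big(\Phi(n,a),\Phi(n,0,a_2,a_3)\big)\le C\big(a_1a_2+\varpi(\epsilon_1^2)\big),\tag{5.5}$$
$$d_{GH}\big(\Phi(n,a),[0,1]\big)\le C\big(a_2+\varpi(\epsilon_1^2)\big).\tag{5.6}$$
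*In type 2, the right side of (5.6) can be replaced by $C\varpi(\epsilon_2^2)$.*

*Proof.* By Lemma 5.3 and (4.1), $\sqrt{\epsilon_1T}/D$ is $O(a_1a_2)$ in type 1 and $O(\epsilon_1)$ in type 2. Theorem 5.2 gives (5.5) at very general points. It extends to all points because $\Phi$ is continuous on $\mathcal M$ and on $\mathcal M(a)$ [OO, Proposition 6.7, Theorem 6.8].

By Alexandrov's theorem, $S$ is the boundary of a convex body, possibly a doubled plane domain. Let $L$ be a longest chord and $h$ the largest distance of a point of the body from $L$. The area of $S$ is at least $|L|h$. Moving along a meridian and then along a cross-section shows that the projection $S\to L$ changes distances by at most $Ch$. So $S$ is within $C\operatorname{area}(S)/\operatorname{diam}S$ of a segment.

We may assume that $w/D$ is small, so that $\operatorname{diam}S\asymp D$. After rescaling, the last error is $C/(\epsilon_1D^2)\asymp\epsilon_2\epsilon_3^{\mp1}$. This proves the remaining claims. ∎

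## 6. Collapsing to flat orbifolds

Near $\mathcal M(b_1)$ and $\mathcal M(c_1)$ we must improve $\sqrt{a_3}$ in (4.2) to $a_3$. We first show that the space is very close to *some* flat orbifold, and then identify that orbifold. In this section we work with sequences and pass to subsequences freely. Constants may depend on the sequence.

### 6.1 Convergence to $\mathcal M(b_1)$

Write $\mathcal C=\mathbb R^3/\pm1$.

**Fact 6.1** ([SZ, §§3.1, 4.1]). *Let $Z$ be a pointed measured limit of rescaled hyperkähler K3 surfaces, of essential dimension three. Then $Z$ is a complete Riemannian orbifold whose singular points are modelled on $\mathcal C$. Its metric is $Ug^\flat$, where $g^\flat$ is flat with holonomy in $\{\pm1\}$ and $U>0$ is $g^\flat$-harmonic. Its measure is a multiple of $U\operatorname{vol}_{g^\flat}$.*

The function $U$ is then positive and harmonic on an $\mathrm{RCD}(0,4)$ space, so it is constant. Thus $Z$ is flat, with its Riemannian measure. If its volume growth is more than quadratic, it is $\mathbb R^3$ or $\mathcal C$.

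**Proposition 6.2.** *Let smooth hyperkähler K3 surfaces $X_i$, of diameter one and volume $v_i$, converge to $Y_0=(\mathbb R^3,q_0)/\Gamma$, where $\Gamma=\mathbb Z^3\rtimes\{\pm1\}$. There are flat metrics $q_i\to q_0$ such that $Y_i=(\mathbb R^3,q_i)/\Gamma$ satisfies $d_{GH}(X_i,Y_i)=O(v_i^{2/3})$.*

*Proof.* We drop the index $i$. Put $r=v^{3/4}$ and $R=v^{2/3}$. Fix $s_0$ so small that every ball of radius $10s_0$ in $Y_0$ is isometric to a ball in $\mathcal C$. We use that locally bounded harmonic functions subconverge, together with the inner products of their gradients, under measured convergence [AH].

**Step 1. All scales above $r$ are flat.** We claim that every ball of radius $s\in[r,s_0]$, rescaled to unit radius and measure, is $o(1)$-close to a unit ball of $\mathcal C$.

If not, fix a small $\eta$ for which $\eta$-closeness fails. Choose a failing ball $B(x,s)$ such that all balls of radius in $[2s,s_0]$ are $\eta$-close to balls of $\mathcal C$. Then $s\to0$. Between $2s$ and $s_0$, volumes grow with exponent at least $2.9$, up to a constant factor. Hence
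$$s^{-4}\operatorname{vol}B(x,s)\le Cv\,s^{-1.1}\to0 .$$
So the blow-up at $(x,s)$ is collapsed. It contains balls close to Euclidean $3$-balls, so it has dimension three, by lower semicontinuity of the essential dimension [Kit]. Its volume growth is more than quadratic, so it is $\mathbb R^3$ or $\mathcal C$. This contradicts the choice of the ball.

In particular, $\mu(B(x,s))=s^3r^{o(1)}$ uniformly for $x\in X$ and $r\le s\le1$.

**Step 2. Harmonic coordinates.** Near each of the eight singular points of $Y_0$, follow the vertex of the approximating cone through the scales $2^{-k}s_0$ down to $r$. At scale $s$ it moves by $o(s)$. We obtain points $p_1,\dots,p_8$ that are within $o(s)$ of the vertex at every scale $s\in[r,s_0]$. Let $d_*$ be the distance to these points.

On $\{d_*>s_0/2\}$, pull back the $\Gamma$-covering of the regular part of $Y_0$ by a continuous approximation. On each dyadic annulus about $p_j$, pull back the double covering of $\mathcal C\setminus0$ in the same way. Arrange that only consecutive regions overlap. On an overlap the two approximations are close up to an isometry of $\mathcal C$, hence homotopic up to that isometry. So the coverings glue to a $\Gamma$-covering of $\{d_*>r\}$, whose group reduces to $\{\pm1\}$ near each $p_j$.

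Let $\mathbf x$ be the $\Gamma$-equivariant harmonic map from this covering to $\mathbb R^3$ whose boundary value near $p_j$ is the corresponding fixed point. Comparison with a uniformly Lipschitz map shows that its $\mu$-energy is bounded. Away from the $p_j$, it therefore converges to an equivariant harmonic map of $\mathbb R^3$ of finite energy. Such a map is the identity.

Near $p_j$, take the fixed point as origin. Then $|\mathbf x|$, extended by zero, is subharmonic. Put $m(s)=\sup_{B(p_j,s)}|\mathbf x|$. When $s/r\to\infty$, the blow-ups of $\mathbf x/m(s)$ are odd harmonic maps on the punctured unit ball of $\mathbb R^3$, bounded by one. They are thus bounded by $C|z|$, with $C$ absolute.

By the maximum principle, for each fixed $K$ we get $m(s/K)\le2CK^{-1}m(s)$ once $i$ and $s/r$ are large. Iteration gives $m(s)\le s\,r^{-o(1)}$. The Cheng–Yau gradient estimate gives
$$|d\mathbf x|\le r^{-o(1)}\qquad\text{on }\{d_*\ge2r\}.$$

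**Step 3. The Gram matrix is almost constant.** By [CC, Theorem 6.33], there is a cutoff $\zeta$ that vanishes on $\{d_*\le2r\}$, equals one on $\{d_*\ge4r\}$, and satisfies $|\nabla\zeta|^2+|\Delta\zeta|\le Cr^{-2}$. For a linear form $\ell$ on $\mathbb R^3$, the function $h=|d(\ell\circ\mathbf x)|^2$ is single valued. Bochner's formula and Cauchy–Schwarz give
$$\Delta(\zeta^2h)\ge-Cr^{-2}h\,1_{\{2r\le d_*\le4r\}} .$$
The left side has integral zero. Hence $\|\Delta(\zeta^2h)\|_{L^1(\mu)}\le r^{1-o(1)}$.

By (3.1), the Green function of $(X,\mu)$ satisfies $|\mathcal G(x,z)|\le C\int_{d(x,z)}^2t\,\mu(B(z,t))^{-1}dt$. For $s\ge r$, Step 1 then bounds the mean of $|\mathcal G(\cdot,z)|$ over $B(x,s)$ by $r^{-o(1)}/(s+d(x,z))$.

Choose $q=q_i$ so that, in $q$-orthonormal coordinates, the matrix $\zeta^2\langle d\mathbf x_a,d\mathbf x_b\rangle$ has mean $I$. By the last two bounds this matrix is $L^1$-close to its mean, so Step 2 gives $q_i\to q_0$.

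Replace $\mathbf x$ by $\zeta\mathbf x$ near the $p_j$. This gives a Lipschitz map $\mathbf x:X\to Y=Y_i$. Let $\mathsf e$ be the norm of $\langle d\mathbf x_a,d\mathbf x_b\rangle-I$. Green's formula gives a positive measure $\nu$ of mass at most $r^{1-o(1)}$ such that
$$\frac1{\mu(B(x,s))}\int_{B(x,s)}\mathsf e\,d\mu\le\int\frac{d\nu(z)}{s+d(x,z)}\qquad(r\le s\le1).\tag{6.1}$$
The change made on $\{d_*\le4r\}$ is accounted for by atoms of $\nu$ at the $p_j$.

For $s\ge R$, the right side of (6.1) tends to zero. So every blow-up of $\mathbf x$ at such scales is harmonic with Gram matrix $I$, and is an isometry of $\mathbb R^3$ or of $\mathcal C$. Near a vertex, the convergence is uniform by the maximum principle. In particular $|\mathbf x|=(1+o(1))d_*$ near $p_j$ when $d_*\ge R$, so the source and the target have the same blow-up. It follows that
$$d_Y(\mathbf x(x),\mathbf x(x'))=d(x,x')+o\big(R+d(x,x')\big).\tag{6.2}$$
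It also follows that $\mathbf x(B(x,s))$ is $o(s)$-dense in $B(\mathbf x(x),s)$ for $s\ge R$. Iterating over the scales, $\mathbf x(X)$ is $o(R)$-dense in $Y$.

**Step 4. The error is $O(R)$.** Let $f=d_Y(\mathbf x(x),\mathbf x(\cdot))$, so that $|\nabla f|^2\le1+\mathsf e$. By (6.2), $|f-H_{R^2}f|\le CR$. By (3.1), (3.2) and (6.1),
$$|\nabla H_{R^2}f|\le1+C\int\frac{d\nu(z)}{R+d(\cdot,z)} .$$
Along a minimizing geodesic, the last term has integral at most $C\nu(X)\log(1/R)=o(R)$. Hence $d_Y(\mathbf x(x),\mathbf x(x'))\le d(x,x')+CR$.

Conversely, let $f=d(x,\cdot)$. Fix a bump function $\varphi\ge0$ supported in the unit ball and equal to one near $0$. For $y\in Y$ at distance at least $10R$ from the singular points, put
$$\varphi_y=\varphi\Big(\frac{\mathbf x-y}R\Big),\qquad\hat f(y)=\frac{\int f\varphi_y\,d\mu}{\int\varphi_y\,d\mu}.$$
Choose $x_y$ with $\mathbf x(x_y)$ within $o(R)$ of $y$. By (6.2), $\varphi_y$ is supported in $B_y=B(x_y,2R)$, and $\int\varphi_y\,d\mu\ge c\mu(B_y)$. On $B_y$ we have $|f-\hat f(y)|\le CR$, and $\mathbf x$ is harmonic.

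Now $\partial_{y_a}\varphi_y=-\langle\nabla\varphi_y,\nabla\mathbf x_a\rangle+O(\mathsf e/R)$. Multiply by $f-\hat f(y)$ and integrate by parts. This gives
$$\partial_a\hat f(y)=\frac{\int\varphi_y\langle\nabla f,\nabla\mathbf x_a\rangle\,d\mu}{\int\varphi_y\,d\mu}+O\Big(\frac1{\mu(B_y)}\int_{B_y}\mathsf e\,d\mu\Big).$$
Any unit direction can serve as a coordinate direction, so $|\nabla\hat f(y)|\le1+C\int(R+d(x_y,z))^{-1}d\nu(z)$.

Integrate this along a minimizing geodesic of $Y$. By (6.2), the error term again contributes $o(R)$, and crossing the eight excluded balls costs $O(R)$. Hence $d(x,x')\le d_Y(\mathbf x(x),\mathbf x(x'))+CR$. ∎

### 6.2 Convergence to $\mathcal M(c_1)$

**Proposition 6.3.** *Let very general points $(n,0,a_2,a_3)$ of type 1 converge to a point over $\mathcal M(c_1)$. Then $\Phi(n,0,a_2,a_3)$ is within $O(a_3^2\log(1/a_3))$ of a flat orbifold $T^2/\pm1$, and these flat metrics converge.*

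*Proof.* By [OO, Theorem 7.9 and §7.2.3], we can choose Weierstrass coefficients $(g_8,g_{12})\to(3G_0^2,G_0^3)$, where the quartic $G_0$ has simple zeros. Put $\Delta_{24}=g_8^3-27g_{12}^2$ and $T=-\log\|\Delta_{24}\|\to\infty$. By [OO, Lemma 7.16], the McLean metric is a constant multiple of
$$\frac1T\cdot\frac{\log\big((|g_8|^3+27|g_{12}|^2)/|\Delta_{24}|\big)+O(1)}{|g_8|^{1/2}+|g_{12}|^{1/3}}\,|dy|^2.\tag{6.3}$$
By the Łojasiewicz inequality, $(g_8,g_{12})$ is within $e^{-cT}$ of a pair $(3G_4^2,G_4^3)$, and $G_4\to G_0$.

Remove the discs of spherical radius $T^{-6}$ about the $28$ zeros of $G_4\Delta_{24}$. Outside these discs, (6.3) equals
$$\Big(1+O\Big(\frac{\log T}T\Big)\Big)\frac{|dy|^2}{(1+\sqrt3)|G_4|},$$
and $|dy|^2/|G_4|$ is a flat orbifold metric.

Inside a disc, (6.3) is at most $C|g_8|^{-1/2}\big(1+\log^+(\|\Delta_{24}\|/|\Delta_{24}|)\big)|dy|^2$. At most two zeros of $g_8$ are near the disc. Hölder's inequality along line segments shows that each disc has diameter $O(T^{-2})$ in both metrics. So the two spaces are $O(T^{-1}\log T)$ apart.

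It remains to show that $T\ge ca_3^{-2}$. Outside the discs, which have small measure, $\operatorname{Im}\tau\le CT$. Apply Theorem 5.2 and (4.1) at the point $(n,1,a_2,a_3)$. They give
$$d_{GH}\big(\Phi(n,1,a_2,a_3),\Phi(n,0,a_2,a_3)\big)\le Ca_3\sqrt T+o(1).$$
The first space has a three-dimensional limit by (4.2), and the second has a two-dimensional limit. So $a_3\sqrt T\ge c$. ∎

### 6.3 Identifying the flat orbifold

**Lemma 6.4.** *Let $k\in\{2,3\}$ and $\Gamma=\mathbb Z^k\rtimes\{\pm1\}$. Let $Y_i=(\mathbb R^k,q_i)/\Gamma$ and $Y_i'=(\mathbb R^k,q'_i)/\Gamma$, where $q_i$ and $q'_i$ converge to a flat metric $q_0$. Let $\xi_i\to0$. Suppose that for every $\eta>0$ and large $i$ there are $\eta$-dense families in $Y_i$ and $Y_i'$ whose corresponding distances differ by at most $C_\eta\xi_i$. Then $d_{GH}(Y_i,Y'_i)=O(\xi_i)$.*

*Proof.* Fix a finite complex of small nondegenerate $k$-simplices in $\mathbb R^k\setminus\frac12\mathbb Z^k$, connected through facets, whose vertices include $p+\{0,1\}^k$ for some $p$.

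For small $\eta$, the correspondence between the families is uniformly close to an isometry of the limit. After changing the marking of $Y_i'$, we may assume that this isometry is the identity. Move the vertices slightly, and equivariantly, to lifts of points of the first family. Map them to the nearby lifts of the corresponding points of the second family, and extend piecewise affinely.

This map changes edge lengths by $O(\xi_i)$. So its linear part on each simplex is $O(\xi_i)$-close to an orientation preserving isometry $(\mathbb R^k,q_i)\to(\mathbb R^k,q_i')$. Adjacent linear parts agree on a hyperplane, so all of them are $O(\xi_i)$-close to a single isometry.

The map preserves the differences between the vertices $p+\{0,1\}^k$. Therefore $q'_i-q_i=O(\xi_i)$. ∎

**Corollary 6.5.** *Let very general points $x=(n,a)\in\mathfrak S$ of type 1 converge to $y$.*

1. *If $y$ lies over $\mathcal M(b_1)$, then $d_{GH}(\Phi(x),\Phi(n,a_1,a_2,0))=O(a_3)$.*
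2. *If $y$ lies over $\mathcal M(c_1)$, then $d_{GH}(\Phi(x),\Phi(n,0,a_2,0))=O(a_1+a_3)$.*

*Proof.* Let $Y$ be the flat orbifold in the statement. Put $\xi=a_3$ in case (1) and $\xi=a_1+a_3$ in case (2).

The space $\Phi(x)$ is within $O(\xi)$ of a flat orbifold $Y'$. In case (1) this follows from Proposition 6.2, since the volume of $\Phi(x)$ is $D^{-4}\asymp a_3^2$. In case (2) it follows from (5.5) and Proposition 6.3. By §2.2, $\Phi(\bar n,a)$ is within $O(\xi)$ of $Y$.

By (4.3) and Proposition 4.1(2), (3), Lemma 6.4 applies to $Y$ and a rescaling of $Y'$ by a factor $1+o(1)$. Comparing diameters shows that this factor is $1+O(\xi)$. ∎

## 7. Proof of the main theorem

### 7.1 Uniform Hölder continuity

Let $(n,a),(n',a')\in\mathfrak S$ be at a small distance $\delta=\lambda^8$. We show that their realizations are $O(\lambda)$ apart, using Lemma 2.1 throughout.

If $a_2\le\lambda^2$, then $a_2'\le C\lambda^2$, and both spaces are within $C\lambda$ of $[0,1]$ by (5.6). So assume $a_2\ge\lambda^2$, and change the coordinates one at a time.

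Changing $n$ moves the period by at most $C\lambda^2$ in $\mathcal D$, and changing $a_2$ moves it by at most $C\lambda^4$. Proposition 4.1 applies to both changes.

Next change $a_1$. If $a_1a_2\ge\lambda^2$, the period moves by at most $C\lambda^4$. Otherwise both spaces are within $C\lambda$ of the same tropical K3 surface, by (5.5).

Finally change $a_3$. If $a_2a_3\ge\lambda^3$, the period moves by at most $C\lambda^2$. Otherwise $a_2a_3$ and $a_2a'_3$ are at most $C\lambda^3$. In that case, if $a_2\le\lambda$ we use (5.6). If $a_2\ge\lambda$, then $a_3,a_3'\le C\lambda^2$ and we use (4.2).

Thus $\Phi|_{\mathfrak S}$ has a Hölder extension of exponent $1/8$ to $\overline{\mathfrak S}$. By (4.2), (5.5), (5.6) and §2.2, this extension is $\Phi$. This proves Theorem I(1).

### 7.2 The rate at every point

Let $y=(n',a')$. If no constant $C_y$ exists, there is a sequence $x=(n,a)\to y$ along which $d_{GH}(\Phi(x),\Phi(y))/\varpi(\delta)\to\infty$, where $\delta=\delta(x,y)$. By continuity we may take the points $x$ very general in $\mathfrak S$. We show that the ratio is in fact bounded along a subsequence.

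If $y\in\mathcal D$, use Proposition 4.1. If $a_2'=0$, then $a_2^2\le C\delta$ and we use (5.6). If $a_3'=0$ in type 2, then $\epsilon_2^2\le C\delta$ and we use the last part of Corollary 5.4.

In the remaining cases, $y$ lies over $\mathcal M(a)$, $\mathcal M(b_1)$ or $\mathcal M(c_1)$. Obtain $x_0$ from $x$ by setting $a_i=0$ whenever $a_i'=0$. These coordinates of $x$ satisfy $a_i^2=O(\delta)$, by Lemma 2.1. So (5.5) and Corollary 6.5 give
$$d_{GH}(\Phi(x),\Phi(x_0))=O(\varpi(\delta)).$$

Also $\delta(x_0,y)=O(\delta)$, and $x_0,y$ lie in the same boundary component. So their invariant distance in that component is $O(\delta)$. On the flat strata, this gives $d_{GH}(\Phi(x_0),\Phi(y))=O(\delta)$. On $\mathcal M(a)$, apply Proposition 4.1 to the planes $\mathbb R(\epsilon^{-1}e_1+\epsilon e_1^*)\oplus V$ for the two values of $V$, and let $\epsilon\to0$. This gives $d_{GH}(\Phi(x_0),\Phi(y))=O(\sqrt\delta)$, and proves Theorem I(2).

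### 7.3 Optimality

Take the surfaces $J_\epsilon$ of §5.3, for a fixed plane $V$ such that $J$ has Picard number two and $j$ is nonconstant. Both conditions hold for very general $V$.

They also hold for very general $V$ containing a given primitive class of square $2d$ in $\langle e_1,e^\vee\rangle^\perp$. Indeed, these planes form a totally real submanifold of maximal dimension, which lies in no proper complex analytic subset. For such $V$, a hyperkähler rotation of $J_\epsilon$ is polarized of degree $2d$.

As $\epsilon\to0$, the periods of $J_\epsilon$ have fixed $n,a_2,a_3$ and $a_1\asymp\epsilon$. They converge to the point $y$ given by $V$, with $\delta\asymp\epsilon^2$. Rescale $J_\epsilon$ to diameter one, and let $G$ and $w$ be as in the proof of Theorem 5.2. Then $w\asymp\varpi(\epsilon^2)$, and $S$ is a fixed surface up to bounded rescaling.

Choose $y_0\in S$ at distance $\sqrt\epsilon$ from a pole of $j$. On $B(y_0,2w)$ we have $\operatorname{Im}\tau\asymp\log(1/\epsilon)$. After our rescaling, (5.4) becomes $|d\beta|_{\tilde g}\le C/w$.

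Let $\chi$ be a $C/w$-Lipschitz cutoff, equal to one on $B(y_0,w)$ and supported in $B(y_0,2w)$. Then $f=w\chi\cos2\pi\beta$ satisfies $|\nabla f|_g^2\le C(2+\vartheta)$. By Lemma 3.1 and (5.1), both $f$ and $\pi$ are $C$-Lipschitz on $G$.

The set $Z=G\cap\pi^{-1}B(y_0,w)$ has diameter at most $Cw$, by (5.2). Its measure is at least $cw^2-C\epsilon^2\ge c'w^2$. Consider a subset of $Z$ of diameter at most $s$. It projects into a ball of radius $Cs$, and $\cos2\pi\beta$ varies on it by at most $Cs/w$. Since $\beta$ is uniformly distributed on each fiber, this subset has measure at most $Cs^2\sqrt{s/w}$.

Suppose now that $d_{GH}(J_\epsilon,\Phi(y))<s\le w$. By Bishop–Gromov on the surface $\Phi(y)$, the set $Z$ is covered by $C(w/s)^2$ subsets of diameter at most $Cs$. Hence
$$c'w^2\le C(w/s)^2\,s^2\sqrt{s/w}.$$
So $s\ge cw\asymp\varpi(\delta)$. This proves Theorem I(3). ∎
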